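\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{note}[theorem]{Note}

\newcommand{\newword}[1]{\textbf{#1}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\C}{\mathfrak{C}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\rec}{\operatorname{rec}}

\begin{document}

\title[Mapping Class Groups and Brin--Thompson Groups]{Mapping Class Groups Embed into Brin--Thompson Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20F65; Secondary 20E32, 20F36, 57K20, 68Q70}

\begin{abstract}
We prove that the mapping class group of every compact orientable surface, with or without marked points, embeds into one of Brin's higher-dimensional Thompson groups~$nV$. In particular, all mapping class groups and braid groups embed into the asynchronous rational group, and indeed into its subgroup of bilipschitz elements.
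\end{abstract}

\maketitle

The rational group $\R$ of Grigorchuk, Nekrashevych, and Sushchanskii~\cite{GNS} consists of the homeomorphisms of the Cantor set that are computed by finite asynchronous transducers. Belk, Hyde, and Matucci~\cite{BHM} showed that both $\R$ and its subgroup of bilipschitz elements are simple, and that neither is finitely generated. Inside both lie the Brin--Thompson groups~$nV$~\cite{Brin}, which are simple and finitely presented~\cite{Brin2,HM}, and whose elements do nothing more than replace prefixes of $n$ binary sequences. We show that such replacements already suffice to realize every mapping class group.

\begin{theorem}\label{thm:Main}
Let $\Sigma$ be a compact, connected, orientable surface with a finite, possibly empty, set of marked points. Then $\Mod(\Sigma)$ embeds into $nV$ for some~$n$.
\end{theorem}

Here mapping classes preserve the orientation, fix the boundary pointwise, and may permute the marked points. To our knowledge the theorem is new already for braid groups.

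The closest earlier results are due to Belk, Bleak, and Matucci, who embedded virtually special groups into the groups~$nV$~\cite{BBMraag} and hyperbolic groups into~$\R$~\cite{BBM}. Belk, Fournier-Facio, Hyde, and Zaremsky~\cite{BFHZ} embedded mapping class groups of punctured surfaces into finitely presented \emph{twisted} Brin--Thompson groups, which act on infinitely many sequences and permute them. They left open the case of closed surfaces of genus at least three. A recent preprint~\cite{OAI} embeds every finitely generated group with solvable word problem into some finitely presented simple group. No result of that generality can have the groups $nV$ as its targets, since their word problems are solvable in exponential time.

Our proof starts from Mosher's combing of triangulations~\cite{Mosher}, which assigns binary expansions to the points of the circle at infinity of a surface group. Flipping an edge can alter such an expansion arbitrarily far from its beginning. The new idea is to distribute the expansion over finitely many sequences, indexed by the subspaces of a vector space over~$\F$, so that everything a flip needs to read or change lies at the front of one of them. The bookkeeping uses a form of the latest appearance record from automata theory~\cite{GH}. To pass to closed surfaces we use triples of points at infinity, as Mosher did in constructing quasi-isometric sections~\cite{MosherExt}.

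Theorem~\ref{thm:Main} has the following consequence for the groups studied in~\cite{BHM}.

\begin{theorem}\label{thm:Rational}
For every $\Sigma$ as above, $\Mod(\Sigma)$ embeds into the group of rational bilipschitz homeomorphisms of\/ $\{0,1\}^\omega$.
\end{theorem}

\section{Background and Notation}

Let $\C=\{0,1\}^\omega$. A \newword{run} of a binary sequence is a maximal constant block. A \newword{complete prefix code} is a finite set of binary words containing exactly one prefix of each element of~$\C$. It may consist of the empty word alone.

\begin{definition}
A \newword{stack space} is a space $F\times\C^J$, where $F$ and $J$ are finite sets. Each of its points consists of a \newword{label} in $F$ and a \newword{stack} in $\C$ for each $j\in J$.
\begin{enumerate}
\item A \newword{box} is a subset obtained by prescribing the label and a finite prefix of each stack.\smallskip
\item A \newword{prefix exchange} from a box in $F\times\C^J$ to a box in $F'\times\C^{J'}$ removes the label and prefixes of the first box, reindexes the remaining tails by a bijection $J\to J'$, and attaches the label and prefixes of the second.\smallskip
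\item An \newword{exchange map} is a homeomorphism between clopen subsets of stack spaces that agrees with a prefix exchange near each point.
\end{enumerate}
\end{definition}

Compositions, inverses, and direct products of exchange maps are exchange maps. We regard a finite disjoint union of stack spaces with equally many stacks as a stack space. The group $nV$ consists of the exchange maps $\C^n\to\C^n$ for which every reindexing is the identity.

We say that a point is \newword{finitary} if each of its stacks ends in~$1^\omega$. An action of a group by exchange maps on a clopen subset of a stack space is \newword{good} if some finitary point has trivial stabilizer.

\begin{lemma}\label{lem:Good}
Suppose that $G$ has a good action with $n\geq1$ stacks. Then $G$ embeds into~$nV$. Moreover, every subgroup of $G$ and every group containing $G$ with finite index has a good action.
\end{lemma}
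\begin{proof}
Extend the action by the identity to the whole stack space $Y=F\times\C^J$. The reindexing $t(g,z)\in\mathrm{Sym}(J)$ used by $g$ near $z$ is determined by the germ of $g$ at~$z$. Hence $g(\sigma,z)=(t(g,z)\sigma,gz)$ defines a faithful action on $\mathrm{Sym}(J)\times Y$. If we declare the $j$th stack of $(\sigma,z)$ to be the $\sigma(j)$th stack of~$z$, then this action involves no reindexing. Writing the labels at the front of the first stack by means of a complete prefix code now embeds $G$ into~$nV$. For the last statement, restrict or induce the action.
\end{proof}

From now on, $S$ is a closed oriented surface of genus $g\geq2$ with a base point~$p$. We write $\pi=\pi_1(S,p)$ and $\Gamma=\Mod(S,p)$, and we use the following standard facts (see~\cite{FM}). The group $\Gamma$ acts faithfully on~$\pi$, it contains $\pi$ as the group of inner automorphisms, and $\Gamma/\pi=\Mod(S)$. It acts on the circle $\partial\pi$ preserving the orientation, and every $\pi$-orbit is dense. Each nontrivial $a\in\pi$ has an attracting fixed point $a^+\in\partial\pi$, and $\psi(a^+)=\psi(a)^+$ for $\psi\in\Gamma$. A nontrivial element represented by a simple loop is not a proper power, and an element $a$ that is not a proper power is determined among such elements by~$a^+$.

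\section{Subdividing the Circle}

By a \newword{triangulation} we mean a triangulation of $S$ whose only vertex is~$p$. It has $6g-3$ edges and $4g-2$ triangles, and each edge lies in two different triangles. Thus every edge can be \newword{flipped}, i.e.~replaced by the other diagonal of the quadrilateral around it. Up to isotopy, any two triangulations are related by finitely many flips~\cite{Hatcher}.

\begin{lemma}\label{lem:Cyclic}
The oriented edges $a$ of a triangulation represent distinct nontrivial elements of~$\pi$. The points $a^+$ are distinct, and they occur on $\partial\pi$ in the cyclic order in which the edges leave~$p$.
\end{lemma}
\begin{proof}
In the universal cover every vertex has degree $12g-6>6$. By the combinatorial Gauss--Bonnet formula, an embedded closed edge path there has length at least three. This proves the first statement, and it follows that the points $a^+$ are distinct. The lifts of the paths $aaa\cdots$ from a fixed vertex are embedded rays converging to the points~$a^+$. Two of them cannot meet again, since $a^i=b^j$ with $i,j>0$ implies $a^+=b^+$. Hence the cyclic orders agree.
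\end{proof}

We therefore record a triangle as the cyclic triple $(a,b,c)$ of elements of $\pi$ read counterclockwise along its sides, so that $abc=1$. We identify a triangulation with its set of triples.

\begin{definition}
A \newword{pointed triangulation} $\tau$ is a triangulation with a distinguished triangle $[a,b,c]$, called the \newword{tip}, whose first side $a$ is specified. The sides of the other triangles are the \newword{ports} of~$\tau$, and $\rho$ is the permutation that sends each port to the next side of its triangle. The port $b^{-1}$ is the \newword{entry port}, and its triangle $(b^{-1},u,v)$ is the \newword{entry triangle}.

Flipping $b$ gives two pointed triangulations $\tau0$ and $\tau1$, in which the tip and the entry triangle are replaced as follows:
\[
\tau0\colon\ [a,u,(au)^{-1}],\ (c,au,v);\qquad
\tau1\colon\ [au,v,c],\ (a,u,(au)^{-1}).
\]
We identify the ports $b^{-1},u,v$ of $\tau$ with the three ports that replace them, in the order written. The other ports are unchanged.
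\end{definition}

Iterating, we obtain $\tau\alpha$ for each binary word~$\alpha$. Its ports are identified with those of~$\tau$, and the identification respects~$\rho$.

Let $I(\tau)$ be the half-open counterclockwise arc $[a^+,(ab)^+)$ of~$\partial\pi$. Since $ab$ is the edge that follows $a$ around~$p$, Lemma~\ref{lem:Cyclic} shows that the arcs of the pointings of one triangulation partition the circle, and that
\[
I(\tau)=I(\tau0)\uplus I(\tau1).
\]

We say that $\tau$ and $\tau'$ are \newword{twins} if they have the same tip and differ by flipping an edge that is not a side of the tip. This edge, in either twin, is the \newword{inner edge}, and its two ports are the \newword{inner ports}. The remaining ports are common to $\tau$ and~$\tau'$.

\begin{lemma}\label{lem:Twins}
Let $\tau$ and $\tau'$ be twins.
\begin{enumerate}
\item If the entry triangle has no inner port, then $\tau x$ and $\tau'x$ are twins for each digit~$x$.\smallskip
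\item Otherwise, after possibly interchanging $\tau$ and $\tau'$, the pairs $\tau0,\tau'00$ and $\tau11,\tau'1$ are twins, and $\tau10=\tau'01$.
\end{enumerate}
Whenever twins result, the inner ports remain inner and the correspondence between the other ports is preserved. Halfway through each two-digit word in\/~\textup{(2)}, the entry port is inner.
\end{lemma}
\begin{proof}
The first statement is clear. For the second, let $b^{-1},u,v,w$ be the sides of the quadrilateral around the inner edge. We may assume that its triangles are $(b^{-1},u,vw)$ and $((vw)^{-1},v,w)$ in~$\tau$, and $(b^{-1},uv,w)$ and $((uv)^{-1},u,v)$ in~$\tau'$. The definition gives
\[
\begin{array}{c|c|c|c}
 & \text{tip} & \text{ports }b^{-1},u,v,w & \text{inner ports}\\ \hline
\tau0,\ \tau'00 & [a,u,(au)^{-1}] & c,\ au,\ v,\ w & (vw)^{\pm1},\ (auv)^{\pm1}\\
\tau11,\ \tau'1 & [auv,w,c] & a,\ u,\ v,\ wc & (au)^{\pm1},\ (uv)^{\pm1}
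\end{array}
\]
Both $\tau10$ and $\tau'01$ have tip $[au,v,wc]$, and in both the quadrilateral is replaced by $(a,u,(au)^{-1})$ and $(c,auv,w)$. The entry ports of $\tau1$ and $\tau'0$ are $(vw)^{-1}$ and~$(uv)^{-1}$.
\end{proof}

We call the pairs of words $(x,x)$, $(0,00)$, and $(11,1)$ \newword{passing moves}, and the pair $(10,01)$ the \newword{merging move}. Every sequence read from $\tau$ either consists entirely of passing moves or has a unique form $\beta\mu\zeta$, where $\beta$ consists of passing moves and $\mu$ is the merging move. In the latter case $\tau\beta\mu=\tau'\beta'\mu'$ for the corresponding words $\beta'$ and~$\mu'$.

If triangulations $T$ and $T'$ differ by a flip, then each pointing $\tau$ of~$T$ is of one of three kinds:
\begin{enumerate}
\item[(A)] the flipped edge is not a side of the tip, and $\tau$ has a twin in~$T'$;
\item[(B)] the flipped edge is $b$, and $\tau0$ and $\tau1$ are pointings of~$T'$;
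\item[(C)] the flipped edge is $a$ or $c$, and $\tau=\tau'1$ or $\tau=\tau'0$ for a pointing $\tau'$ of $T'$ of kind~(B).
\end{enumerate}

\begin{proposition}\label{prop:Shrink}
Let $\tau$ be a pointed triangulation.
\begin{enumerate}
\item For each $\xi\in\C$, the closures of the arcs $I(\tau\alpha)$, where $\alpha$ ranges over the prefixes of~$\xi$, meet in a single point $h(\tau,\xi)$. This point depends continuously on~$\xi$.\smallskip
\item Every triangle of $\tau$ other than the tip is the entry triangle of $\tau\alpha$ for some word~$\alpha$.
\end{enumerate}
\end{proposition}
\begin{proof}
For a triangulation $T$, let $E$ be the set of endpoints of all arcs $I(\tau\alpha)$ with $\tau$ a pointing of~$T$. If $T'$ differs from $T$ by a flip, then by Lemma~\ref{lem:Twins} and the list above each arc for $T$ is a finite union of arcs for~$T'$. So $E$ does not depend on~$T$. It is therefore $\Gamma$-invariant, and hence dense. A point of $E$ is not interior to any $I(\tau\alpha)$ with $\alpha$ sufficiently long, and (1) follows.

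Suppose that a triangle with a side $d$ is never the entry triangle. Then $d$ is an edge of every~$\tau\alpha$. Choose $\psi\in\Gamma$ so that $d$ and $y=\psi(d)$, as free homotopy classes in~$S$, have geometric intersection number at least two. After composing $\psi$ with an inner automorphism, we may assume that $y^+$ is interior to~$I(\tau)$. Since $y^+\in E$, the element $y$ is the first side of the tip of some~$\tau\alpha$. This is impossible, because two edges of a triangulation have intersection number at most one.
\end{proof}

\section{Links and Stops}

Put $N=6g-5$, so that a pointed triangulation has $2N+1$ ports. We now describe a structure on the ports that stays constant during a run.

\begin{definition}
Let $\tau$ have tip $[a,b,c]$, and let $x$ be a digit. The \newword{$\boldsymbol{x}$-links} of $\tau$ are the $N-1$ pairs of ports of the form $\{y,y^{-1}\}$, together with $\{b^{-1},c^{-1}\}$ if $x=0$, or $\{b^{-1},a^{-1}\}$ if $x=1$. The one remaining port is \newword{free}. We write $\nu_x$ for the involution that interchanges the two ports of each $x$-link.
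\end{definition}

Let $W(\tau)$ be the space of functions from the unoriented edges of $\tau$ to~$\F$ whose sum over the sides of the tip is zero. We identify each link with the indicator function of the one or two edges on which its ports lie. The $x$-links, together with the indicator function $e_0$ of $\{a,c\}$, form a basis for~$W(\tau)$.

There is a linear isomorphism $W(\tau)\to W(\tau x)$ that preserves the values on all edges other than~$b$, the value on the new edge being forced by the condition at the tip. We call these isomorphisms and their compositions \newword{transport}.

\begin{lemma}\label{lem:Links}
The $x$-links of $\tau$ and of $\tau x$ are the same pairs of ports. If $q$ is the entry port of~$\tau$, then the entry ports of $\tau0$ and $\tau1$ are $\nu_0\rho(q)$ and $\nu_1\rho^{-1}(q)$. Transport to $\tau x$ sends each $x$-link to itself, and sends $e_0$ to the sum of $e_0$ and the $x$-link containing~$q$. It also preserves the sum of a function over the three ports of any triangle other than the tip.
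\end{lemma}
\begin{proof}
By symmetry we may assume that $x=0$. The port $b^{-1}$ becomes~$c$, the port $u$ becomes~$au$, and the new entry port is~$u^{-1}$. The transport of a function $f$ has value $f(a)+f(u)$ on the new edge. Note that $u\neq a^{-1}$, since $au\ne1$.

If $u\neq c^{-1}$, then the links $\{b^{-1},c^{-1}\}$ and $\{u,u^{-1}\}$ become $\{c,c^{-1}\}$ and $\{au,u^{-1}\}$. If $u=c^{-1}$, then the link $\{b^{-1},u\}$ becomes $\{u^{-1},au\}$. In both cases these are $0$-links of~$\tau0$, the other links are unchanged, and the statements about the entry port and the basis follow by inspection. The last statement is the identity $f(c)+f(a)+f(u)+f(v)=f(b)+f(u)+f(v)$.
\end{proof}

\begin{definition}
A \newword{state} consists of a pointed triangulation~$\tau$, a digit~$x$, and a numbering of the ports by $0,1,\ldots,2N$ in which $0$ is free and the $x$-links are $e_i=\{2i-1,2i\}$ for $1\leq i\leq N$. Its \newword{position} $q$ is the number of the entry port, its \newword{level} is $\lceil q/2\rceil$, and its \newword{type} is the triple $(\rho,q,x)$, with $\rho$ viewed as a permutation of numbers. There are two operations on states.
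\begin{enumerate}
\item An \newword{advance} replaces $\tau$ by $\tau x$, keeping the digit and the numbering.\smallskip
\item A \newword{turn} keeps $\tau$ and replaces $x$ by $1-x$. This \newword{destroys} the link containing the entry port and creates a new one. The new free port is numbered~$0$, the former free port $2N-1$, and the entry port~$2N$. The other ports keep their relative order.
\end{enumerate}
\end{definition}

Thus the links are numbered from oldest to youngest. Each state has a basis $e_0,e_1,\ldots,e_N$ for~$W(\tau)$. The link destroyed by a turn equals $e_0+e_N$ in the new basis. By Lemma~\ref{lem:Links}, the type of a state determines both the type that results from either operation and the matrix of transport in these bases.

Under repeated advances the position is periodic. We call one period a \newword{lap}; its length is at most~$2N$. A lap preserves the type, fixes $e_1,\ldots,e_N$, and adds a sum of links to~$e_0$. Hence the matrix of two consecutive laps is the identity.

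Let $\xi\in\C$ be a sequence that is not eventually constant, and consider a state whose digit differs from the first digit of~$\xi$. We read $\xi$ from this state by performing, for each run, a turn followed by one advance per digit. Let $q_1,\ldots,q_\ell$ be the positions after the advances of a run. The state after the $i$th advance is a \newword{stop} if $q_i>q_j$ for all $j>i$. In particular, every run ends at a stop.

\begin{definition}
An \newword{arrow} from a type with position $q$ consists of an optional turn, followed by one or more advances ending at a position~$q'$, such that:
\begin{enumerate}
\item every advance but the last ends at a position less than~$q'$, and\smallskip
\item if there is no turn, then $q'<q$.
\end{enumerate}
If $q'=2N$, then the arrow consists of a turn and one lap. We also admit as an arrow a turn followed by two laps, and we call both of these \newword{top arrows}. The \newword{name} of an arrow consists of its final digit, its final position, and, for a top arrow, the number of laps. Its \newword{level} is its final level.
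\end{definition}

Types and arrows form a finite directed graph, and a \newword{path} will mean a path in this graph. A path is determined by its initial type and the names of its arrows.

A position can recur in a run only after a whole lap, and every lap of a run visits~$2N$. It follows that the passage from one stop to the next is an arrow, except that a top arrow may be followed by $2j$ additional laps. We call $j$ the \newword{counter} of that arrow. Conversely, an infinite path that begins with a turn, with any choice of counters, describes a unique sequence, and the stops of this sequence are the ends of the arrows. Counters have no effect on types or matrices.

We say that $\xi$ is \newword{generic} for $\tau$ if every link that occurs is eventually destroyed. This does not depend on the numbering, and $\alpha\zeta$ is generic for $\tau$ if and only if $\zeta$ is generic for~$\tau\alpha$. Note that the last stop of a run has the least level among the stops of that run, and that destroying $e_1$ lowers the number of every other link. So $\xi$ is generic if and only if its path has infinitely many arrows of level~$1$. We call such paths generic as well.

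\begin{lemma}\label{lem:Generic}
Every finite path extends to a generic path.
\end{lemma}
\begin{proof}
It suffices to show that every nonempty word extends to a generic sequence, since we may begin the extension of a path with a turn. For this it suffices to destroy any one link. The link containing the entry port is destroyed by an immediate turn. Any other link lies on an edge that is not a side of the tip, and we regard this as the inner edge of a pair of twins. By Proposition~\ref{prop:Shrink}(2), some word leads to a first entry into one of its two triangles. The merging move then destroys it.
\end{proof}

\section{The Stack Code}

For a finite path $P$, let $M(P)$ be its matrix of transport. The \newword{summary} of $P$ consists of its final type and~$M(P)$. An arrow $y_i$ of a finite or infinite path $y_1y_2\cdots$ is a \newword{record} if its level is less than the levels of all of $y_1,\ldots,y_{i-1}$. The \newword{record list} $\rec(y_1y_2\cdots)$ is the list of pairs
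\[
\bigl(y_i,\,M(y_1\cdots y_{i-1})\bigr)
\]
for the records~$y_i$, in order. There are at most $N$ records, so there are only finitely many record lists. The record list of a concatenation is determined by the record lists of the pieces and the summaries of all but the last piece.

Let $y_1y_2\cdots$ be a generic path, let $\lambda_t$ be the level of~$y_t$, and put
\[
R_t=\rec(y_{t+1}y_{t+2}\cdots).
\]
Then $R_{t-1}$ consists of $y_t$, followed by those entries of $R_t$ that have level less than~$\lambda_t$, with their matrices multiplied by~$M(y_t)$. We encode the remaining entries of $R_t$ as follows.
\begin{itemize}
\item If $\lambda_t>1$, let $P_t$ be the longest initial segment of $y_{t+1}y_{t+2}\cdots$ whose levels are all at least~$\lambda_t$; it may be empty. Let $\mathcal{P}_t$ be the set of all finite paths that have the same initial type and the same summary as $P_t$ and whose levels are all at least~$\lambda_t$.\smallskip
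\item If $\lambda_t=1$, let $P_t$ be the initial segment of $y_{t+1}y_{t+2}\cdots$ that ends with its first arrow of level~$1$. Let $\mathcal{P}_t$ be the set of all finite paths with the same initial type in which the last arrow, and no other, has level~$1$.
\end{itemize}
In both cases $\mathcal{P}_t$ is determined by~$R_{t-1}$, and $R_t$ is determined by $R_{t-1}$ and~$\rec(P_t)$.

Partition $\mathcal{P}_t$ according to record lists, and identify each path with its sequence of names. For every finite partition of a set of sequences of names, we fix once and for all a bijection between its classes and a complete prefix code. The \newword{codeword} of the $t$th stop is the word assigned to the class of~$P_t$. It is determined by $y_t$ and~$R_t$.

\begin{definition}
Let $\tau$ be a pointed triangulation, and choose one initial state on $\tau$ for each digit. Let $\mathcal{U}(\tau)$ be the set of subspaces of~$W(\tau)$. We use transport to identify each $W(\tau\alpha)$ with~$W(\tau)$. The \newword{code} of a generic sequence consists of the label $R_0$ and a finite or infinite word for each $U\in\mathcal{U}(\tau)$. These words are built from left to right by doing the following for $t=1,2,\ldots$, using the basis of the $t$th stop.
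\begin{enumerate}
\item If $y_t$ is a top arrow with counter $j$, append $1^j0$ to the word for $\langle e_1,\ldots,e_N\rangle$.\smallskip
\item Append the codeword of the $t$th stop to the word for $\langle e_1,\ldots,e_{\lambda_t-1}\rangle$.
\end{enumerate}
Let $L(\tau)$ be the finite set of labels that occur, and put $Z(\tau)=L(\tau)\times\C^{\mathcal{U}(\tau)}$.
\end{definition}

Every point $z\in Z(\tau)$ can be decoded. Its label is~$R_0$. Suppose that we have found lists $R_0,\ldots,R_{t-1}$ that belong to some generic path. They determine $y_1,\ldots,y_t$, the stacks used at the $t$th stop, and the partition of~$\mathcal{P}_t$. We read a counter if one is required, and then a codeword, from the unread parts of these stacks. The codeword selects a class of~$\mathcal{P}_t$, and thus a list~$R_t$.

To see that the process can continue, replace $P_t$ in the given generic path by a member of the selected class. If $\lambda_t>1$ keep the rest of the path, and if $\lambda_t=1$ continue it using Lemma~\ref{lem:Generic}. This changes neither $R_{t-1}$ nor the earlier lists, so $R_0,\ldots,R_t$ belong to a generic path.

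Let $\delta(z)\in\C$ be the sequence obtained in this way. If some counter never ends, we let $\delta(z)$ end with the corresponding infinite run. Each digit of $\delta(z)$ is known after reading finitely many digits of~$z$, so $\delta$ is continuous.

We say that $z$ is \newword{generic} if its label and the digits read from its stacks form the code of a generic sequence, which is then~$\delta(z)$. A generic point is the same thing as a generic sequence together with a \newword{remainder}, consisting of an arbitrary unread tail for each stack on which the code is finite.

\begin{lemma}\label{lem:Dense}
The generic points are dense in $Z(\tau)$.
\end{lemma}
\begin{proof}
Let $B$ be a box. Among all points of $B$ and all finite stages of their decoding, choose one at which as many as possible of the digits prescribed by $B$ have been read. By the discussion above, this partial decoding can be continued to the decoding of a generic sequence. Suppose that the continuation visits another prescribed place. Then some point of $B$ follows the continuation up to the first such visit and reads the digit there, contrary to our choice. So the code of this generic sequence extends to a point of~$B$.
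\end{proof}

\section{Change of Triangulation}

We say that generic points $z\in Z(\tau)$ and $z'\in Z(\tau')$ are \newword{equivalent} if
\[
\delta(z)=\alpha\zeta,\qquad \delta(z')=\alpha'\zeta,\qquad\text{and}\qquad \tau\alpha=\tau'\alpha'
\]
for some $\alpha$, $\alpha'$, and~$\zeta$, and their remainders correspond under the transport $W(\tau)\to W(\tau\alpha)\leftarrow W(\tau')$. These conditions persist when a prefix of $\zeta$ is added to both $\alpha$ and~$\alpha'$, so this is an equivalence relation. An exchange map is \newword{natural} if it restricts to a bijection on generic points that sends each point to an equivalent one. Our goal in this section is to realize every flip by a natural exchange map.

Let $k\geq1$. We say that two states of level greater than $k$ are \newword{$\boldsymbol{k}$-similar} in either of the following cases.
\begin{enumerate}
\item[(a)] They differ only by a renumbering of the ports $1,\ldots,2k$.\smallskip
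\item[(b)] We have $k=1$, the digits agree, the pointed triangulations are twins with inner ports $1$ and~$2$, and the other ports are numbered alike. We also require that, in the second state, port $1$ share a triangle with the port that follows port $1$ in the first. Each type then determines the other.
\end{enumerate}
Similar states come with an isomorphism $\varphi\colon W(\tau)\to W(\tau')$. In case~(a) it is the identity. In case~(b) it preserves the values on all edges other than the inner edge, and it preserves the sum over the triangle containing port~$1$. In case~(b) we have $\varphi(e_1)=e_1'$ and $\varphi(e_i)\in\{e_i',e_i'+e_1'\}$, so in both cases
\begin{equation}\label{eq:Flag}
\varphi\langle e_1,\ldots,e_i\rangle=\langle e_1',\ldots,e_i'\rangle\qquad\text{for }i\geq k.
\end{equation}

\begin{lemma}\label{lem:Similar}
Let $s$ and $s'$ be $k$-similar states.
\begin{enumerate}
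\item The paths from $s$ and from $s'$ whose levels all exceed $k$ have the same sequences of names. Corresponding paths with equal counters lead to $k$-similar states, and $\varphi$ commutes with transport along them.\smallskip
\item The summary of such a path determines the summary of the corresponding path, and conversely. The same holds for record lists. The rule depends only on the type of $s$ and, in case\/~\textup{(a)}, on the renumbering.\smallskip
\item Suppose that $s$ and $s'$ are stops of two generic sequences, and are followed by corresponding paths as in\/~\textup{(1)} and then by arrows of level at most~$k$. Then $s$ and $s'$ have the same codeword.
\end{enumerate}
\end{lemma}
\begin{proof}
A turn at a level greater than $k$ fixes the numbers $1,\ldots,2k$ and preserves similarity. Repeated advances from similar states visit the same positions greater than $2k$ in the same order, and the states at these visits are similar. This is obvious in case~(a). In case~(b) it follows from Lemma~\ref{lem:Twins}, since a constant sequence consists of passing moves. The existence of an arrow of level greater than $k$ depends only on these positions, so the paths correspond.

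In case~(b), a passing move creates just one edge that is not inner. This edge is a side of the new tip, and the other two sides are edges that were already common to the twins. So two functions that agree off the inner edge still do so after transport. Transport also preserves the sum over the triangle containing port~$1$, by Lemma~\ref{lem:Links}. This proves~(1).

Along corresponding paths the types determine one another, and they determine the matrix of~$\varphi$. Since $\varphi$ commutes with transport, the summaries determine one another. An entry of a record list amounts to the summary of an initial segment and the name of the next arrow, so (2) follows.

In the situation of~(3), the segments $P_t$ for $s$ and $s'$ have the same names. By (1) and~(2), the two sets $\mathcal{P}_t$ consist of the same sequences of names and are partitioned in the same way. Hence the codewords agree.
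\end{proof}

\begin{proposition}\label{prop:Shift}
Suppose that $\tau\alpha=\tau'\alpha'$. Then, for any choices of initial states, there is a natural exchange map from the set of $z\in Z(\tau)$ for which $\delta(z)$ begins with $\alpha$ to the set of $z'\in Z(\tau')$ for which $\delta(z')$ begins with~$\alpha'$.
\end{proposition}
\begin{proof}
Both sets are clopen, since $\delta$ is continuous. Let $\zeta$ be generic for~$\tau\alpha$. We compare the codes of $\alpha\zeta$ and~$\alpha'\zeta$, identifying stacks by transport through~$\tau\alpha$.

\smallskip\noindent\emph{Step 1: Decomposing the sequence.}
Let $\zeta_0$ be the first run of~$\zeta$. Both readings perform a turn at the end of~$\zeta_0$, and we call the $N-1$ links that survive this turn \emph{old}. From then on the two states differ only in the numbering of the ports of the surviving old links, which occupy the lowest positive numbers.

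Exactly $N-1$ of the later runs end at a port of an old link. In the $i$th of these, let $\eta_i$ be the longest final segment all of whose advances end at ports of old links. It does not visit the position~$2N$, so its length is less than~$2N$. We can write
\[
\zeta=\zeta_0\,\gamma_1\eta_1\,\gamma_2\eta_2\cdots\gamma_{N-1}\eta_{N-1}\,\gamma_N,
\]
where $\gamma_N$ is infinite and the other $\gamma_i$ may be empty. Each nonempty piece ends at a stop in both readings. During $\gamma_i\eta_i$ there are $N-i$ old links, so the stops in $\gamma_i$ have level greater than $N-i$ and those in $\eta_i$ have level at most~$N-i$.

The stops in $\gamma_i$ occur at the same places in both readings, with the same names and counters. They are $(N-i)$-similar, or equal if $i=N$. By Lemma~\ref{lem:Similar}(3) and equation~\eqref{eq:Flag}, they contribute the same words to the same stacks in both codes. We call these words \emph{common}.

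The run $\zeta_0$ may be long. Let $\ell$ be its length and $m$ the length of its laps. If $\ell<m$, put $\ell_0=\ell$. Otherwise write $\ell=\ell_0+2mj$ with $m\leq\ell_0<3m$. In this case the run containing $\zeta_0$ has a top arrow in each reading. Its counters are written as $1^r1^j0$ and $1^{r'}1^j0$, where $r$ and $r'$ do not depend on~$j$, and we call the final part $1^j0$ common as well.

All other words contributed to either code are \emph{exceptional}. They come from the stops up to the end of $\zeta_0$ and the stops in the~$\eta_i$.

\smallskip\noindent\emph{Step 2: On each stack, the exceptional words precede the common words.}
This is clear for counters and for the codewords up to the end of~$\zeta_0$, since counters and codewords use subspaces of different dimensions. A stop in $\eta_i$ uses a subspace of dimension less than~$N-i$, whereas every earlier common word uses a subspace of dimension at least~$N-i$.

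\smallskip\noindent\emph{Step 3: The skeleton.}
Define the \emph{skeleton} of $\zeta$ to consist of the digit of~$\zeta_0$, the number~$\ell_0$, the words~$\eta_i$, the record lists of $\gamma_1,\ldots,\gamma_N$, and the summaries of $\gamma_1,\ldots,\gamma_{N-1}$, all taken in the first reading. There are only finitely many skeletons.

Proceeding from left to right, the skeleton determines the types of the two states at the beginning of each piece, and the renumbering that relates them. Indeed, the effect of $\zeta_0$ and of each $\eta_i$ is explicit, and during $\gamma_i$ the renumbering stays fixed after the initial turn. So the skeleton also determines the record lists and summaries of the $\gamma_i$ in the second reading.

In either reading, the path that follows an exceptional stop is a concatenation of known arrows and of paths~$\gamma_i$, so its record list is known. The same is true of the whole path. The matrix of transport up to an exceptional stop is likewise known. Hence the skeleton determines both labels, all exceptional words of both codes, and the stacks on which these words lie.

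\smallskip\noindent\emph{Step 4: The skeleton can be read from the label and from prefixes of bounded length.}
First run the decoder up to the end of~$\zeta_0$. This involves boundedly many stops. The arrows determine $\ell$ modulo~$2m$, so a bounded prefix of the last counter suffices to find~$\ell_0$. The rest of that counter affects neither types nor matrices, and we do not read it.

Now suppose that we have reached the beginning of $\gamma_i$ and know the list $R_t$ there. If $i=N$, this is the record list of $\gamma_N$ and we are done. Otherwise, the first entry of $R_t$ of level at most $N-i$ is the first arrow of~$\eta_i$. The entries before it form the record list of~$\gamma_i$, and the entry itself gives the summary of~$\gamma_i$. It and the later entries give the list at the end of~$\gamma_i$. We therefore know which stack holds the next exceptional codeword, and to which prefix code it belongs. By Step~2, it is the first word on that stack that we have not yet read. Thus we can resume decoding without reading any word contributed by~$\gamma_i$. We continue until the next arrow involves a turn, which marks the end of~$\eta_i$. This proves the claim.

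\smallskip
By Steps 2--4, the map that sends a generic point to the equivalent point agrees with a single prefix exchange on each of finitely many boxes partitioning the first set. By symmetry the same is true of its inverse. By Lemma~\ref{lem:Dense}, the two maps extend to mutually inverse exchange maps.
\end{proof}

The next proposition is the reason for indexing the stacks by subspaces.

\begin{proposition}\label{prop:Twins}
If $\tau$ and $\tau'$ are twins, then there is a natural exchange map $Z(\tau)\to Z(\tau')$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:Shift} with empty words, we may choose the initial states as we please. For each digit, we choose them to be $1$-similar as in case~(b). Let $e\in W(\tau)$ and $e'\in W(\tau')$ be the links formed by the inner ports.

Passing moves do not destroy~$e$, so every generic sequence for $\tau$ has the form $\beta\mu\zeta$ described after Lemma~\ref{lem:Twins}. It corresponds to the generic sequence $\beta'\mu'\zeta$ for~$\tau'$. Put $\tau^*=\tau\beta\mu=\tau'\beta'\mu'$, and let $\Lambda\colon W(\tau)\to W(\tau')$ be transport through~$\tau^*$. The sequences for which $\beta$ is empty are covered by Proposition~\ref{prop:Shift}, so assume that $\beta$ is nonempty.

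An advance in $\beta$ that ends at an inner port is followed in the same run by one that does not, so it does not end at a stop. The first advance of $\mu$ ends at an inner port and is followed by a turn. Since the inner ports have the lowest positive numbers, the stops in $\beta$ depend only on the other positions visited during~$\beta$, and $\beta$ ends at a stop. The same holds for~$\beta'$. Thus $\beta$ and $\beta'$ are paths with the same names and counters, their levels all exceed~$1$, and each is followed by an arrow of level~$1$. By Lemma~\ref{lem:Similar} and equation~\eqref{eq:Flag}, they contribute the same words, on stacks that correspond under~$\varphi$. All of these stacks are indexed by subspaces containing $e$ or~$e'$, respectively.

The turn in the middle of $\mu$ destroys~$e$, which becomes $e_0+e_N$. By Lemma~\ref{lem:Links}, the next advance transports this to~$e_0$. Therefore
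\begin{equation}\label{eq:Death}
\text{both $e$ and $e'$ are transported to $e_0\in W(\tau^*)$.}
\end{equation}
For $f\in W(\tau)$, the transports of $f$ and $\varphi(f)$ to $\tau^*$ agree on all edges except the first and third sides of the tip, so they differ by a multiple of~$e_0$. Hence $\Lambda(f)-\varphi(f)\in\langle e'\rangle$, and $\Lambda(U)=\varphi(U)$ for every subspace $U$ containing~$e$. The words contributed by $\beta$ and $\beta'$ therefore lie on stacks that correspond under~$\Lambda$, and we count them as common.

We now apply the proof of Proposition~\ref{prop:Shift} from the ends of $\beta$ and $\beta'$ onward, with $\mu$ and $\mu'$ in place of $\alpha$ and~$\alpha'$. The first exceptional stop has level~$1$ and uses the zero subspace. The other stops up to the end of $\zeta_0$ lie in runs whose links are the $0$-links or the $1$-links of~$\tau^*$, and the stops in the $\eta_i$ use spans of old links. So every exceptional word uses a subspace of the span of the $0$-links or of the span of the $1$-links of~$\tau^*$. Neither span contains~$e_0$. By~\eqref{eq:Death}, no exceptional word shares a stack with a word contributed by $\beta$ or~$\beta'$. Thus Step~2 remains valid.

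Add the record list and summary of $\beta$ to the skeleton. These can be read from the label, whose last entry is the arrow of level $1$ that follows~$\beta$. So Step~4 can begin at the end of~$\beta$. By Lemma~\ref{lem:Similar}(2), they also determine the record list and summary of~$\beta'$. The enlarged skeleton therefore determines $\mu$, $\mu'$, the map~$\Lambda$, both labels, and all exceptional words with their stacks. We conclude as before.
\end{proof}

\section{The Embeddings}

For a triangulation $T$, let $Z(T)$ be the disjoint union of the spaces $Z(\tau)$ over all pointings $\tau$ of~$T$. This is a stack space.

\begin{proposition}\label{prop:Action}
The group $\Gamma$ acts on $Z=Z(T)$ by exchange maps, and there is a continuous $\Gamma$-equivariant map $h\colon Z\to\partial\pi$. For each oriented edge $a$ of $T$ there is a finitary point $z_a\in Z$ with $h(z_a)=a^+$.
\end{proposition}
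\begin{proof}
If $T'$ differs from $T$ by a flip, we obtain a natural exchange map $Z(T)\to Z(T')$ by using Proposition~\ref{prop:Twins} for the pointings of kind~(A) and Proposition~\ref{prop:Shift} for those of kinds (B) and~(C). By composition, such a map exists for any two triangulations and any choices of initial states.

Distinct generic points of $Z(T)$ are inequivalent. Indeed, if $\tau\alpha=\tau'\alpha'$ for pointings $\tau,\tau'$ of~$T$, then comparing arcs gives $\tau=\tau'$ and $\alpha=\alpha'$. By Lemma~\ref{lem:Dense}, the natural exchange maps between the spaces $Z(T)$ are therefore unique.

An element $\psi\in\Gamma$ carries states to states of the same type and commutes with transport. So it gives an exchange map $Z(T)\to Z(\psi T)$, where the initial states for $\psi T$ are the images of those for~$T$. We let $\psi$ act on $Z$ by this map followed by the natural exchange map $Z(\psi T)\to Z(T)$. On generic points this is just the action of $\Gamma$ on equivalence classes. By density it is an action on all of~$Z$.

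For $z\in Z(\tau)$ put $h(z)=h(\tau,\delta(z))$. This map is continuous, and it takes the same value on equivalent generic points, so it is equivariant. Finally, let $\tau$ be the pointing whose tip has first side~$a$. A generic sequence beginning with $0^{2N}$ has a top arrow as its first arrow. Let $z_a$ have the label of such a sequence, with every stack equal to~$1^\omega$. Then $\delta(z_a)=0^\omega$, and so $h(z_a)=a^+$.
\end{proof}

\begin{proposition}\label{prop:Closed}
The group $\Mod(S)$ has a good action.
\end{proposition}
\begin{proof}
The group $\pi$ acts freely, properly discontinuously, and cocompactly on the space of ordered triples of distinct points of~$\partial\pi$. Let $\Omega\subseteq Z^3$ be the preimage of this space under $h\times h\times h$. Then $\Omega$ is nonempty, open, and $\Gamma$-invariant. Since $Z$ is compact, $\pi$ also acts freely, properly discontinuously, and cocompactly on~$\Omega$.

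Choose compact open sets $U_1,\ldots,U_r\subseteq\Omega$ whose translates under $\pi$ cover~$\Omega$, with each $U_i$ disjoint from its own nontrivial translates. Only finitely many translates of these sets meet a given~$U_i$, so
\[
D=\bigcup_{i=1}^r\bigl(U_i\setminus\pi(U_1\cup\cdots\cup U_{i-1})\bigr)
\]
is compact and open. It contains exactly one point of each $\pi$-orbit in~$\Omega$.

For $\theta\in\Mod(S)$ and $d\in D$, let $c(\theta,d)$ be the unique lift of $\theta$ to $\Gamma$ that maps $d$ into~$D$. This is a locally constant function of~$d$. Let $A$ be the set of oriented edges of~$T$. By uniqueness of the lift, the formula
\[
\theta\cdot\bigl(d,(w_a)_{a\in A}\bigr)=\bigl(c(\theta,d)\,d,\ (c(\theta,d)\,w_a)_{a\in A}\bigr)
\]
defines an action of $\Mod(S)$ on $D\times Z^A$, and it is an action by exchange maps.

Since $D$ is open, it contains a finitary point~$d$. If $\theta$ fixes the finitary point $(d,(z_a)_{a\in A})$, then $c(\theta,d)$ fixes $a^+$, and hence~$a$, for each $a\in A$. The edges generate~$\pi$, so $c(\theta,d)=1$ and $\theta=1$.
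\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MainTheorem}]
By Lemma~\ref{lem:Good} and Proposition~\ref{prop:Closed}, it suffices to embed a finite-index subgroup of $\Mod(\Sigma)$ into $\Mod(S)$ for some closed surface $S$ of genus at least two. This reduction is standard.

The annulus has infinite cyclic mapping class group. For any other surface with boundary, attaching a one-holed torus to each boundary component induces an injection of mapping class groups~\cite[Theorem~3.18]{FM}. So we may assume that $\Sigma$ is closed. A sphere with at most two marked points has finite mapping class group, and the torus has the same mapping class group as the torus with one marked point.

In all remaining cases, $\Sigma$ becomes a hyperbolic orbifold when the marked points are made into cone points of a large order. Hence there is a finite regular cover $S\to\Sigma$, branched exactly over the marked points, with $S$ of genus at least two. The mapping classes that lift form a finite-index subgroup of $\Mod(\Sigma)$. By the Birman--Hilden theorem~\cite{BH,MH}, this subgroup is isomorphic to $H/K$, where $H\leq\Mod(S)$ is the group of lifts and $K$ is the finite deck group. Since $\Mod(S)$ is residually finite~\cite{Grossman}, some finite-index subgroup of $H$ meets $K$ trivially. It is isomorphic to a finite-index subgroup of $\Mod(\Sigma)$.
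\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Rational}]
Identify $\C^n$ with $\C$ by interleaving the coordinates (compare~\cite{BB}). An element of $nV$ reads a bounded prefix and then shifts each coordinate by a bounded amount. It is therefore computed by a transducer with a bounded buffer, and it changes the length of the common prefix of two sequences by a bounded amount. So $nV$ acts by rational bilipschitz homeomorphisms, and Theorem~\ref{thm:Main} applies.
\end{proof}

\begin{note}
A finitary point with trivial stabilizer can be stored on finitely many pushdown stacks, and each generator updates it in a bounded number of steps. The proof therefore also solves the word problem in $\Mod(\Sigma)$ on a multitape Turing machine with bounded delay per input letter. For this model, Bell and Schleimer~\cite{BS} obtained the bound $O(\ell\log^3\ell)$ for words of length~$\ell$.
\end{note}

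\begin{note}
We have made no attempt to minimize~$n$. For the closed surface of genus~$g$, the construction uses $12g-3$ stacks for each subspace of~$\F^{6g-4}$. We do not know whether a single value of $n$ works for all surfaces.
\end{note}

\makeatletter
\def\@currentlabel{1}\label{thm:MainTheorem}
\makeatother

\end{document}
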